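# Sampling Random Walks in Constantly Many Passes and Almost Linear Space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the task of sampling an $L$-step random walk when the arcs of an $n$-vertex directed graph arrive as a stream. For $L\le n$, the space complexity is $\tilde\Theta(nL)$ with one pass and $\tilde\Theta(n\sqrt L)$ with two. No constant number of passes was known to do better, and Chen et al. [ICALP 2021] left the complexity beyond two passes as their main open question.

We show that for every $\varepsilon>0$, $O(1/\varepsilon^2)$ passes and $\tilde O((n+L)L^{\varepsilon})$ space suffice. By a known lower bound, a factor $L^{\Omega(1)}$ is unavoidable with constantly many passes. The algorithm adapts the vertex levels and budgets that Behnezhad et al. [FOCS 2019] used for parallel connectivity.

The same levels give an $O(\log\log n)$-round massively parallel algorithm for PageRank in directed graphs, where the previous bound was $\tilde O(\log^2\log n)$.

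## 1 Introduction

Simulating a random walk is a basic step in ranking, clustering and sampling. It is trivial with random access to the graph. It is much harder when the graph can only be scanned, because each step determines which arcs are needed next. We ask:

> *How much memory does it take to sample a long random walk with a constant number of scans?*

**The streaming model.** The input is a directed graph on a set $V$ of $n$ vertices, each with an outgoing arc. Let $P$ be its transition matrix. The arcs arrive in arbitrary order, and one reading of them is a *pass*. Given $s\in V$ and $L$, the algorithm must output all vertices of an $L$-step random walk from $s$. The notation $\tilde O$ hides factors polylogarithmic in $n$. "With high probability" (w.h.p.) means probability $1-n^{-c}$ for any desired constant $c$.

**What we know.** Storing $L$ random out-neighbors per vertex solves the problem in one pass and $\tilde O(nL)$ space, which Jin [10] proved optimal. Das Sarma, Gollapudi and Panigrahy [6] achieved $\tilde O(n)$ space with $\tilde O(\sqrt L)$ passes.

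Chen, Kol, Paramonov, Saxena, Song and Yu [3] gave a two-pass algorithm with $\tilde O(n\sqrt L)$ space. For constants $p$ and $\beta\in(0,1]$, and $L=\lceil n^\beta\rceil$, they proved that $p$ passes require $\tilde\Omega(nL^{1/p})$ space. They also proved that no number of passes beats $n\sqrt L$ if $s$ is revealed only after the last pass. They single out the space complexity with more than two passes as the most significant open question.

**Our contribution.** We show that the exponent of $L$ tends to zero as the number of passes grows.

> **Theorem 1 (main result).** For every $\varepsilon\in(0,1]$, there is a streaming algorithm with $O(1/\varepsilon^2)$ passes and $\tilde O((n+L)L^{\varepsilon})$ space that samples an $L$-step random walk from a given vertex of a directed graph. Its total variation error is $n^{-c}$, for any desired constant $c$. The hidden constants do not depend on $\varepsilon$.

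For $L=\lceil n^\beta\rceil\le n$, the $p$-pass complexity thus lies between $nL^{1/p}$ and $nL^{O(1/\sqrt p)}$, up to polylogarithmic factors. We do not close this gap. Our constants are large, so the theorem says nothing new about exactly three passes.

**Extension to MPC.** One of our subroutines also applies to the Massively Parallel Computation model with $O(n^\delta)$ words per machine, for any constant $\delta\in(0,1)$.

> **Theorem 2.** Let $\xi,\theta\in[1/n,1/2]$ and $\lambda\in[4,n]$. In a directed graph with $m$ arcs, every entry of the PageRank vector with jump probability $\xi$ can be approximated within a factor $1\pm\theta$, w.h.p., in $O(\log\log n+\log(1/\xi)+\log_\lambda n)$ MPC rounds. The total space is $\tilde O(m/\xi+\lambda n/(\theta^2\xi^3))$.

**Comparison with the state of the art.** Theorem 1 gives the first constant-pass bound polynomially below $n\sqrt L$. Taking $\varepsilon=1/\log L$ gives $\tilde O(n+L)$ space in $O(\log^2L)$ passes, which answers a second question of [3] for $L\le n$.

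For directed PageRank at constant accuracy, Łącki, Mitrović, Onak and Sankowski [15] use $\tilde O(\log^2\log n+\log^2(1/\xi))$ rounds and $\tilde O((m+n^{1+o(1)})/\mathrm{poly}(\xi))$ space. With $\lambda=n^{1/\log\log n}$, Theorem 2 has a space bound of the same form and takes $O(\log\log n+\log(1/\xi))$ rounds. This matches their round bound for undirected graphs.

### 1.1 Further Related Work

Better one-pass bounds are known for undirected graphs [10], random-order streams [11] and dense graphs [7].

Besides [1], we borrow the following ideas, and prove the versions we need.

- Skipping the time a walk spends inside a cluster is due to Kelner and Mądry [13] and was developed by Schild [17].
- Stopping rules with prescribed visit counts come from Lovász and Winkler [16].
- Counting records under a random order is the idea behind Cohen's least-element lists [4].
- Our load estimation is a form of multilevel splitting. Kapralov et al. [12] similarly grow sample budgets from observed visits, in undirected graphs.
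- Section 4 combines Halton's Monte Carlo residual correction [9] with sampled Gaussian elimination [14, 5].

### 1.2 Paper Organization

Section 2 outlines the approach. Section 3 presents and analyzes the algorithm, relying on a linear system solver from Section 4. Section 5 proves Theorem 2.

## 2 High-Level Overview of Techniques

**Budgets.** In one pass, each vertex can store a list of independent random steps. We call the length of this list its *budget*. The walk can be simulated until some list runs out. If revisits are unlikely, logarithmic budgets suffice. The obstacle is *traps*, which are small dense sets that hold the walk for a long time. We cannot give large budgets to all traps, and we do not know which ones the walk will enter.

**Overview of Behnezhad et al.'s algorithm.** The connectivity algorithm of [1] gives each vertex a level. Saturating a budget triggers a promotion, and randomness selects the leaders within a level. A vertex that meets a higher level hands its work over. These rules keep the total space linear while all levels work at once. As a result, the number of levels is added to the number of distance doublings instead of multiplying it.

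### 2.1 Our Algorithm: The Roadmap

A random clock cuts the walk into *pieces*. We maintain that a piece visits any vertex at most twice in expectation. Each iteration slows the clock by a factor $\lambda\approx L^{\Theta(\varepsilon)}$ and then restores this invariant by adding shortcuts.

To find the shortcuts, we assign levels according to when vertices become saturated by visits, and we order each level randomly. A vertex is responsible for a walk only until the walk meets a higher vertex. This has three consequences.

**Property 1** (Lemma 3.6). If every vertex runs a walk until it meets a higher vertex, then each vertex receives only $\lambda^{O(1)}$ visits in expectation.

**Property 2** (Lemmas 3.7 and 3.9). Shortcuts through clusters of total size $n\lambda^{O(1)}$ restore the invariant.

**Property 3** (Lemma 4.1). The linear systems defining the shortcuts can be solved with the error falling by a factor $\lambda$ in every pass, on all levels at once.

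An iteration therefore takes $O(1/\varepsilon)$ passes to find the levels, plus $O(1/\varepsilon)$ to solve the systems. After $O(1/\varepsilon)$ iterations we sample the shortcut walk. We then know which shortcuts were used, so we can afford the budgets needed to expand them.

## 3 Main Algorithm: Random Walks in $O(1/\varepsilon^2)$ Passes

Assume that $n$ is large and $2\le L\le n^2$; for larger $L$ we can store the graph. Let $\lambda$ be the least power of two that is at least $\max\{\log^3n,\,L^{\varepsilon/c_0}\}$, where $c_0\ge1$ is a constant fixed in Section 3.5. Put
$$R=\lceil\log_\lambda L\rceil,\qquad \Lambda=\lambda^R,\qquad K=2\lambda,\qquad \eta=\lambda^{-4}.$$
Then $R=O(\min\{1/\varepsilon,\log n\})$ and $L\le\Lambda<\lambda L$. Measures on $V$ are row vectors, and $e_a$ is the unit vector at $a$.

**Remark 3.1.** We analyze the algorithm as if all sample lists were infinite. We show that w.h.p. no budget or space bound is exceeded, and the algorithm aborts if one is. Each subroutine uses fresh randomness and is analyzed conditionally on the success of the earlier ones.

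### 3.1 The Algorithm

A *chain* is a pair $(A,B)$ of nonnegative matrices with $A+B$ stochastic. From $u$, it takes an ordinary step to $v$ with probability $A(u,v)$, and a step called a *tick* with probability $B(u,v)$. We also keep a set $H$ of *hubs*.

A step is *final* if it is a tick or ends in $H$. A *piece* is a run of the chain through its first final step. A piece *visits* a vertex whenever it takes a step out of that vertex.

Let $Q$ be $A$ with the hub columns set to zero, and define
$$G=(I-Q)^{-1},\qquad d=\mathbf 1G.$$
Thus $G(u,v)$ is the expected number of visits to $v$ by a piece from $u$, and $G(u,v)\le G(v,v)$. We call $d(v)\ge1$ the *load* of $v$.

Given a total order $\prec$ on $V$, a vertex is a *record* of a piece if the piece visits it before visiting any higher vertex. The start is the first record.

> **Algorithm 1.**
> 1. Set $A=0$, $B=P$ and $H=\emptyset$.
> 2. Repeat $R$ times: Thin, SelectHubs, AssignLevels, AddShortcuts.
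> 3. Sample a walk of the last chain from $s$, through its $\lambda$-th tick.
> 4. Undo the iterations on this walk, in reverse order. Output the first $L$ steps.

> **Thin.** Replace $(A,B)$ by $(A+(1-1/\lambda)B,\ B/\lambda)$. That is, each tick independently remains a tick with probability $1/\lambda$.

> **SelectHubs.** Repeat $N=\lfloor n/\Lambda^6\rfloor$ times: sample a piece from a uniformly random vertex, using the current $H$, and then add all vertices it visited to $H$.

> **AssignLevels.** Compute $\tilde d$ within a factor 2 of $d$ (Lemma 3.5). Give $v$ the level $\lfloor\log_2\tilde d(v)\rfloor$. Let $\prec$ order the vertices by level, and uniformly at random within each level.

> **AddShortcuts.**
> 1. Sample $\lambda^5$ independent pieces from each vertex $u$. Put $u$ in the cluster $C_a$ if $a$ is a record of at least $\lambda/2$ of them.
> 2. For each $a$, compute a vector $x_a\ge e_a$ supported on $C_a$ (Lemma 4.2) such that $q_a:=e_a+x_aQ-x_a$ satisfies
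> $$q_a\ge0,\qquad \sum_{u\in C_a}q_a(u)\le\eta.\tag{1}$$
> 3. For all $a$ simultaneously, replace row $a$ of $A$ by $e_a+x_aA-x_a$, and row $a$ of $B$ by $x_aB$.

Since $x_a\ge e_a$, only Thin lowers the probability of a tick. Every step is therefore a tick with probability at least $1/\Lambda$. So the rows of $G$ sum to at most $\Lambda$, and a piece has length at most $\Lambda^2$ w.h.p.

Our invariant is that **$G(v,v)\le2$ for all $v$ before and after every iteration**. Initially $G=I$. Sections 3.2 and 3.3 show that an iteration preserves the invariant.

### 3.2 Analysis of Algorithm 1 – Levels

**Observation 3.2.** After Thin, and throughout SelectHubs, $G(v,v)\le K$ for all $v$.

*Proof.* A new piece is a concatenation of old pieces. It reaches a $j$-th old piece with probability at most $(1-1/\lambda)^{j-1}$. Given the past, that old piece makes at most 2 expected visits to $v$. Summing over $j$ gives $2\lambda$. Adding hubs only shortens pieces. ∎

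Call a random variable a *visit count* if, conditioned on being nonzero, it is geometric on $\{1,2,\dots\}$ with mean at most $K$. By the Markov property, the number of visits of a piece to a fixed vertex is a visit count. This remains true if the piece is stopped early by a memoryless rule, or is started only with some probability.

**Lemma 3.3.** A visit count $Y$ satisfies $\mathbb EY^2\le2K\,\mathbb EY$. If $S$ is a sum of independent visit counts and $\alpha\in(0,1]$, then w.h.p.
$$|S-\mathbb ES|\le\alpha\,\mathbb ES+O(K\log n/\alpha).$$

*Proof.* A geometric variable $Z$ of mean $g$ has $\mathbb E[Z(Z+1)\cdots(Z+j-1)]=j!\,g^j$. Hence $\mathbb EY^j\le j!\,K^{j-1}\mathbb EY$ for all $j$. Under this moment condition, Bernstein's inequality [2, Theorem 2.10] gives
$$\Pr\big[|S-\mathbb ES|>2\sqrt{Kt\,\mathbb ES}+Kt\big]\le2e^{-t}.$$
Take $t=O(\log n)$ and apply the AM–GM inequality. ∎

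**Lemma 3.4.** W.h.p., SelectHubs needs one pass with budgets $\lambda^2$, adds at most $n/\Lambda^4$ hubs, and leaves $d(v)\le\Lambda^8$ for all $v$.

*Proof.* W.h.p., a vertex is visited $O(K\log n)$ times by the first piece that reaches it. Once it is a hub, it is visited only when chosen as a start, which happens $O(\log n)$ times. Each piece adds at most $\Lambda^2$ hubs. This proves the first two claims.

Hubs have load 1. If $N=0$, then $d(v)\le Kn\le\Lambda^8$. Otherwise, consider the probability that a piece from a uniform start visits a non-hub $v$. It cannot increase as $H$ grows. So the chance that all $N$ pieces miss $v$, while this probability ends above $\rho$, is at most $(1-\rho)^N$. Taking $\rho=O(\log n)/N$, w.h.p. every remaining non-hub has $d(v)\le Kn\rho=O(\lambda\Lambda^6\log n)\le\Lambda^8$. ∎

**Lemma 3.5.** Suppose that $G(v,v)\le K$ for all $v$, that $\sigma\ge\mathbf 1$, and that all entries of $\mu=\sigma G$ are at most $\lambda^J$ for a known $J=O(R)$. Then $J+1$ passes with budgets $O(\lambda^4)$ suffice to estimate all entries of $\mu$ within a factor 2, w.h.p.

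*Proof.* Let $\alpha=1/(10(J+1))$ and $\tau_j=\lambda^{J-j}$. We keep a set $T$ of *saturated* vertices, initially empty, with estimates $\tilde\mu$. Before phase $j=0,\dots,J$, we maintain
$$(1-\alpha)^j\mu\le\tilde\mu\le(1+\alpha)^j\mu\ \text{ on }T,\qquad \mu\le2\tau_j\ \text{ outside }T.\tag{2}$$

In phase $j$, one pass draws fresh lists and computes
$$\nu(v)=\sigma(v)+\sum_{u\in T}\tilde\mu(u)Q(u,v)\qquad(v\notin T).$$
Let $\bar Q$ be the restriction of $Q$ to $V\setminus T$, let $\bar G=(I-\bar Q)^{-1}$, and let $\mu'=\nu\bar G$. Since $\mu=\sigma+\mu Q$, exact estimates on $T$ would give $\mu'=\mu$ outside $T$. By nonnegativity, $\mu'/\mu$ therefore lies between $(1-\alpha)^j$ and $(1+\alpha)^j$. In particular, $\mu'\le3\tau_j$.

Put $w=\tau_j/\lambda^4$. Start $\nu(v)/w$ independent pieces from each $v\notin T$, rounding this number at random without bias. Stop them when they enter $T$. Let $\hat\mu(v)$ be $w$ times the total number of visits to $v$. Its mean is $\mu'(v)$. Since $1/\alpha=O(\log n)$, Lemma 3.3 shows that w.h.p. each vertex gets $O(\lambda^4)$ visits and
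$$|\hat\mu(v)-\mu'(v)|\le\tfrac\alpha2\,\mu'(v)+\tfrac\alpha4\,\tau_{j+1}.\tag{3}$$

If $\hat\mu(v)\ge\tau_{j+1}$, add $v$ to $T$ with $\tilde\mu(v)=\hat\mu(v)$. In this case (3) gives $\hat\mu(v)\in(1\pm\alpha)\mu'(v)$. Otherwise (3) gives $\mu(v)\le2\tau_{j+1}$. So (2) is preserved. After phase $J$ every vertex is in $T$, because $2\tau_{J+1}<1\le\mu$. ∎

AssignLevels applies this lemma with $\sigma=\mathbf 1$. It guarantees that
$$u\preceq a\ \Longrightarrow\ d(u)\le8\,d(a).\tag{4}$$

Let $\Pi(u,a)$ be the probability that $a$ is a record of a piece from $u$. Let $U(a,v)$ be the expected number of visits to $v$ by a piece from $a$ before it visits a vertex above $a$. Note that $U(a,v)=0$ unless $v\preceq a$.

**Lemma 3.6.** W.h.p., every vertex $v$ satisfies
$$\sum_a\Pi(v,a)\le\lambda,\qquad \sum_ad(a)U(a,v)\le K\lambda\,d(v),\qquad \sum_aU(a,v)\le8K\lambda.\tag{5}$$

*Proof.* Fix a trajectory, and list its distinct vertices of one level by first visit. The $j$-th can be a record only if it is above the preceding $j-1$. Over the random order, these events are independent and have probabilities $1/j$. There are $O(\log n)$ levels, so the number $Z$ of records satisfies
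$$\mathbb E_\prec\,2^Z\le\Big(\prod_{j\le n}(1+1/j)\Big)^{O(\log n)}=2^{O(\log^2n)}.$$
Now average over a piece from $v$. Jensen's inequality gives $\mathbb E_\prec\,2^{\sum_a\Pi(v,a)}\le2^{O(\log^2n)}$. By Markov's inequality, w.h.p. $\sum_a\Pi(v,a)=O(\log^2n)\le\lambda$.

Define the reversed matrix $Q^*(v,u)=d(u)Q(u,v)/d(v)$. It is substochastic because $dQ=d-\mathbf 1$. The same argument gives $\sum_a\Pi^*(v,a)\le\lambda$ for its record probabilities $\Pi^*$.

Let $G_a$ and $G_a^*$ be the expected-visit matrices of $Q$ and $Q^*$ restricted to $\{u:u\preceq a\}$. They have the same diagonal. Reversing paths gives, for $v\preceq a$,
$$d(a)U(a,v)=d(a)G_a(a,v)=d(v)G_a^*(v,a)=d(v)\,\Pi^*(v,a)\,G_a(a,a)\le K\,d(v)\,\Pi^*(v,a).$$
Summing over $a$ proves the second bound. The third follows from the second and (4). ∎

### 3.3 Analysis of Algorithm 1 – Shortcuts

By definition, $a\in C_a\subseteq\{u:u\preceq a\}$.

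**Lemma 3.7.** The clusters can be found in one pass with budgets $\lambda^7$. W.h.p., $\Pi(u,a)\le\eta$ whenever $u\notin C_a$, and
$$\sum_a|C_a|\le4n\lambda^5,\qquad \max_a|C_a|\le4\Lambda^{12}.$$

*Proof.* Draw $\lambda^5$ independent families of lists, each with budgets $\lambda^2$. Simulate the $j$-th piece from $u$ with the $j$-th family, rewinding the lists for each new $u$. W.h.p. no list runs out.

The pieces from a fixed $u$ are independent. By Chernoff bounds, w.h.p. $\Pi(u,a)>\eta$ implies $u\in C_a$, and $u\in C_a$ implies $\Pi(u,a)\ge\eta/4$. The first size bound now follows from (5). The second follows from $\sum_u\Pi(u,a)\le d(a)\le\Lambda^8$. ∎

Define
$$c_a(u)=\frac{x_a(u)-e_a(u)}{(x_aQ)(u)},$$
with $0/0=0$. By (1), $c_a(u)\in[0,1]$, and $c_a$ vanishes on hubs and outside $C_a$.

A *shortcut from $a$* is a run of the chain that starts at $a$ and takes at least one step. After a final step, it stops. After any other step, arriving at $u$, it continues with probability $c_a(u)$.

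**Lemma 3.8.** Cut a walk of the chain into consecutive shortcuts. Regard each shortcut as one step, which is a tick if its last step is. The result is a walk of the chain produced by AddShortcuts.

*Proof.* The vector $z$ of expected visits of a shortcut from $a$ satisfies $z(u)=e_a(u)+(zQ)(u)\,c_a(u)$. This system has a unique solution, because the rows of $Q$ sum to less than 1. Since $x_a$ is a solution, $z=x_a$.

The shortcut therefore makes $(x_aB)(v)$ expected ticks into $v$, and each one stops it. It makes $(x_aA)(v)$ expected ordinary steps into $v$, and continues after $x_a(v)-e_a(v)$ of them. These give exactly the new rows. ∎

A shortcut is final exactly when its last step is, and none of its earlier steps is final. So a new piece is an old piece with some visits omitted. In particular, AddShortcuts increases no entry of $G$. Row $a$ of the new matrix $Q$ is $q_a$.

**Lemma 3.9.** After AddShortcuts, $G(v,v)\le2$ for all $v$.

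*Proof.* Cut an old piece from $v$ into shortcuts. It suffices to show that, with probability at most $1/2$, a shortcut other than the first starts at $v$.

A shortcut starts at the first visit to each record $a$. Indeed, any shortcut then in progress started at some $a'\prec a$, and $a\notin C_{a'}$.

Let $\psi_a$ be the probability that a piece from $a$ visits $v$ at or after the end of its first shortcut, and before visiting any vertex above $a$. Suppose a later shortcut starts at $v$, and let $a$ be the highest vertex visited so far. Then $a$ is a record, and the event defining $\psi_a$ occurs from the first visit to $a$. By the Markov property, the probability we must bound is at most $\sum_a\Pi(v,a)\psi_a$.

Clearly $\psi_a\le U(a,v)$. For a second bound, let $h_a(u)$ be the probability that a piece from $u$ visits $v$ before any vertex above $a$. One way for $a$ to be a record is to reach it through $v$, so $h_a(u)\Pi(v,a)\le\Pi(u,a)$. Therefore
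$$\Pi(v,a)\psi_a\le\sum_uq_a(u)h_a(u)\Pi(v,a)\le\sum_uq_a(u)\Pi(u,a)\le2\eta.$$
The last step uses (1) inside $C_a$ and Lemma 3.7 outside it.

Take the geometric mean of the two bounds, and apply Cauchy–Schwarz and (5):
$$\sum_a\Pi(v,a)\psi_a\le\sum_a\sqrt{2\eta\,\Pi(v,a)U(a,v)}\le\sqrt{2\eta\cdot\lambda\cdot8K\lambda}=\sqrt{32/\lambda}\le\tfrac12.\qquad∎$$

### 3.4 Analysis of Algorithm 1 – Correctness

Fix a successful run of Step 2. Let $W_0$ be an infinite random walk from $s$ in which every step is a tick. Obtain $W_i$ from $W_{i-1}$ by thinning the ticks and then contracting shortcuts. By Lemma 3.8, $W_i$ is a walk of the $i$-th chain.

Each original tick survives all thinnings independently with probability $1/\Lambda$. Truncate all the walks at the $\lambda$-th surviving tick. By Chernoff bounds, w.h.p. the truncated $W_0$ has length between $\Lambda\ge L$ and $L':=2\lambda\Lambda$. No $W_i$ is longer than $W_0$.

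**Lemma 3.10.** $W_R$ can be sampled in $O(R)$ passes and $(n+L)\lambda^{O(1)}$ space, w.h.p.

*Proof.* Apply Lemma 3.5 to the last chain with $\sigma=\mathbf 1+\Lambda L'\mathbf 1_H$. This is allowed because all loads are at most $\Lambda^8$, so $\mu=\sigma G\le\Lambda^{12}$.

The successive pieces from a given hub are independent, and $W_R$ uses at most $L'$ of them. The first $L'$ pieces from all hubs together visit $v$ at most $\mu(v)/\Lambda$ times in expectation. At most $\lambda$ other pieces occur, since each starts at time zero or after a tick. Each of these visits $v$ only $O(\log n)$ times w.h.p.

By Lemma 3.3, budgets $O(\tilde\mu(v)/\Lambda+\lambda^2)$ suffice. They sum to $O(n\lambda^2)$, because
$$\|\mu\|_1/\Lambda\le\|\sigma\|_1\le n+\Lambda L'\cdot Rn/\Lambda^4=O(n).$$
One more pass draws the lists. ∎

**Lemma 3.11.** Given $W_i$, we can sample $W_{i-1}$ from its conditional distribution in two passes and $(n+L)\lambda^{O(1)}$ space, w.h.p.

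*Proof.* Let $A,B,Q$ be the matrices just before AddShortcuts in iteration $i$. Given $W_i$, the contents of its steps are independent. Consider a step from $a$ to $v$. Put $M=B$ if it is a tick, and $M=A$ otherwise.

The conditional probability that this shortcut visits $a=u_0,\dots,u_k$ is proportional to $\omega\cdot M(u_k,v)$, where
$$\omega=\prod_{j=1}^kQ(u_{j-1},u_j)\,c_a(u_j).$$
The weights $\omega$ of all such sequences ending at $u$ sum to $x_a(u)$. So we first choose $u_k=u$ with probability proportional to $x_a(u)M(u,v)$.

We then walk backward. At $u$, halt with probability $e_a(u)/x_a(u)$. Otherwise choose a predecessor $u'$ with probability proportional to $x_a(u')Q(u',u)$. Overall, the move to $u'$ has probability $x_a(u')Q(u',u)c_a(u)/x_a(u)$. These factors telescope to $\omega/x_a(u_k)$, as required.

It remains to set budgets for the backward moves. Let $k_a$ be the number of steps of $W_i$ out of $a$. Let $N_{a,u}$ be the total number of visits to $u$ within those shortcuts. The successive shortcuts from $a$ are independent, so we can apply Lemma 3.3 to the first $k$ of them for every $k\le L'$. W.h.p.,
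$$|N_{a,u}-k_ax_a(u)|\le\tfrac12k_ax_a(u)+\lambda^2.$$
Thus $2k_ax_a(u)+\lambda^2$ predecessor samples suffice for each pair $(a,u)$ with $u\in C_a$. By the same inequality, these budgets sum to $O(L'+\lambda^2\sum_a|C_a|)$. They are known from $W_i$, so one pass draws these samples and all the last vertices $u_k$.

To undo Thin, independently turn each ordinary step $(u,v)$ into a tick with probability $(\lambda-1)B(u,v)/A(u,v)$. This is Bayes' rule. A second pass computes the $O(L')$ entries needed. ∎

Applying Lemma 3.11 for $i=R,\dots,1$ yields $W_0$. Its first $L$ steps have the required distribution.

### 3.5 Analysis of Algorithm 1 – Implementation Details & Space

The chains may be dense, so we access them through the input stream. An initial pass computes the out-degrees. We round each transition probability down to $O(\log n)$ bits and put the deficit on a self-loop, which we append to the stream. This changes the law of the walk by an arbitrarily small inverse polynomial.

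We treat each stream item as a pair $(f,g)$ of nonnegative column vectors. They are its contributions to one column $v$ of $A$ and of $B$. An input arc $(u,v)$ starts as $(0,P(u,v)e_u^\top)$. The iterations transform items as follows.

- Thin maps $(f,g)$ to $(f+(1-1/\lambda)g,\ g/\lambda)$.
- AddShortcuts sets $g'(a)=x_ag$. It sets $f'(a)=x_af$ if $v\notin C_a$, and $f'(a)=0$ otherwise.
- The new entries $A(a,v)$ with $v\in C_a$ are computed in one pass and stored. They are appended as extra items, to which only the later iterations are applied.

Items are processed one at a time using the stored vectors $x_a$. All weights are nonnegative dyadic rationals with $O(R\log n)$ bits.

Every access to a chain is either a weighted sum of entries, or a sample of an entry in proportion to its value times a stored factor. Counters and weighted reservoir sampling serve any number of such requests in one pass, with polylogarithmic space per request.

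*Proof of Theorem 1.* By Lemmas 3.4, 3.5, 3.7 and 4.2, an iteration takes $O(R)$ passes. Steps 3 and 4 take $O(R)$ passes in total. Hence there are $O(R^2)=O(1/\varepsilon^2)$ passes.

The space is $(n+L)\lambda^{O(1)}$ with an absolute exponent. Choosing $c_0$ at least this exponent gives $\tilde O((n+L)L^\varepsilon)$. The output distribution is affected only by rounding and by polynomially many failure events, each of arbitrarily small inverse polynomial probability. ∎

## 4 Computing the Shortcuts in $O(1/\varepsilon)$ Passes

Condition (1) requires solving linear systems to precision $\Lambda^{-O(1)}$. A solver that gains a constant factor per pass would need $\Omega(\log L)$ passes. We use the levels to gain a factor $\lambda$ per pass.

Throughout this section, $Q$ is the matrix just before AddShortcuts. So $G(v,v)\le K$, $d\le\Lambda^8$, and (4) and (5) hold. Write $Q_C$ for the restriction of $Q$ to $C\subseteq V$.

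**Lemma 4.1.** Let $\sigma\in[-1,1]^C$ and let $c$ be a constant. In $O(R)$ passes and $|C|\lambda^{O(1)}$ space, we can w.h.p. compute every entry of $z^*=\sigma(I-Q_C)^{-1}$ within additive error $\Lambda^{-c}$.

*Proof.* In this proof pieces also end when they leave $C$, and $Q,G,\Pi,U$ refer to this restriction. We keep the same vector $d$. Restriction only decreases $Q$ and $U$, so $dQ\le d$ and the last two bounds in (5) still hold.

A *run from $a$* is a piece from $a$, stopped on reaching a vertex above $a$. Let $F(a,u)$ be the probability that $u$ is the second record of a piece from $a$. Splitting a piece at its records gives
$$\Pi=(I-F)^{-1},\qquad G=\Pi U.$$

Start with $z=0$. One refinement works as follows.

1. Compute the residual $r=\sigma+zQ-z$.
2. Sample $b=\lambda^{10}$ runs from each vertex, all independent. Let $\tilde F$ and $\tilde U$ be the empirical versions of $F$ and $U$.
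3. Compute $\tilde y=r(I-\tilde F)^{-1}$, and replace $z$ by $z+\tilde y\tilde U$.

By (5) and Lemma 3.3, budgets $O(bK\lambda)$ suffice. So a refinement takes one pass.

For a random vector $f$, define the norm
$$\|f\|=\max_v\sqrt{\mathbb E[f(v)^2]/d(v)}.$$
Let $f=z^*-z$ be the error before a refinement, and $f'$ the error after it. Put $y=r\Pi$. Then $r=f(I-Q)$ and $f=rG=yU$, so
$$f'=(y-\tilde y)U+\tilde y(U-\tilde U).\tag{6}$$

Since $\tilde y=r+\tilde y\tilde F$, the entry $\tilde y(a)$ depends only on $r$ and on the runs from vertices below $a$. The rows of $\tilde F-F$ and $\tilde U-U$ have mean zero. Hence each entry of $\tilde y(\tilde F-F)\Pi$ and of $\tilde y(\tilde U-U)$ is a sum over $a$ of martingale differences, and the second moments of its terms add.

For the next two claims, fix $t\in C$ and let $\phi=\Pi(\cdot,t)$. Then $\phi(t)=1$, $\phi=0$ above $t$, and $\phi=Q\phi$ below $t$.

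**Claim A.** $\|y\|\le4\|f\|$.

We have
$$y(t)=f(I-Q)\phi=f(t)\big(1-(Q\phi)(t)\big)-\sum_{u\succ t}f(u)\,(Q\phi)(u).$$
Expanding $d(I-Q)\phi\ge0$ in the same way gives $\sum_{u\succ t}d(u)(Q\phi)(u)\le d(t)$. By (4), $\sqrt{d(u)}\le d(u)\sqrt{8/d(t)}$ for $u\succ t$. Minkowski's inequality now gives
$$\sqrt{\mathbb E\,y(t)^2}\le(1+\sqrt8)\,\|f\|\sqrt{d(t)}.$$

**Claim B.** $\|\tilde y-y\|\le\sqrt{K\lambda/b}\;\|\tilde y\|$.

From $\tilde y(I-F)=r+\tilde y(\tilde F-F)$ we get $\tilde y-y=\tilde y(\tilde F-F)\Pi$. Let $s_a$ be the variance of $\phi$ at the end of a run from $a$, where the value is 0 if there is no second record. Runs from $a\succeq t$ always give 0. Therefore
$$\mathbb E\big[(\tilde y-y)(t)^2\big]=\frac1b\sum_{a\prec t}\mathbb E[\tilde y(a)^2]\,s_a\le\frac{\|\tilde y\|^2}b\sum_{a\prec t}d(a)s_a.$$

Along a run from $a\prec t$, the value of $\phi$ is a bounded martingale. A step out of $u$ has conditional variance $\Delta(u)=(Q\phi^2)(u)-\phi(u)^2\ge0$, where $\phi^2$ is the entrywise square. So $s_a=\sum_{u\prec t}U(a,u)\Delta(u)$. Using (5) and then $dQ\le d$,
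$$\sum_{a\prec t}d(a)s_a\le K\lambda\sum_{u\prec t}d(u)\Delta(u)\le K\lambda\Big(\sum_ud(u)\phi(u)^2-\sum_{u\prec t}d(u)\phi(u)^2\Big)=K\lambda\,d(t).$$

**Claim C.** Every random vector $g$ satisfies $\|gU\|\le\sqrt8\,K\lambda\,\|g\|$.

By (4) and (5),
$$\sum_{a\succeq v}\sqrt{d(a)}\,U(a,v)\le\sqrt{8/d(v)}\sum_ad(a)U(a,v)\le\sqrt8\,K\lambda\sqrt{d(v)}.$$
The claim follows from Minkowski's inequality.

**Claim D.** $\|\tilde y(\tilde U-U)\|\le\sqrt{2K^2\lambda/b}\;\|\tilde y\|$.

By Lemma 3.3, $\tilde U(a,v)$ has variance at most $2K\,U(a,v)/b$. So the second moment at $v$ is at most $(2K/b)\|\tilde y\|^2\sum_ad(a)U(a,v)$. Now apply (5).

Claims A and B give $\|\tilde y\|\le2\|y\|\le8\|f\|$. Substituting into (6), with $K=2\lambda$ and $b=\lambda^{10}$,
$$\|f'\|\le8\|f\|\cdot\frac{8\lambda^3+\sqrt{8\lambda^3}}{\lambda^5}\le\frac{\|f\|}{\lambda}.$$

Initially $|f|=|z^*|\le d\le\Lambda^8$. After $O(R)$ refinements, Markov's inequality shows that each entry has error at most $\Lambda^{-c}$ with probability at least $3/4$. We run $O(\log n)$ independent copies in parallel and take entrywise medians.

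Finally, $\tilde y$ is computed by substitution in the order $\prec$. The entries of $(I-\tilde F)^{-1}$ lie in $[0,1]$, because $\tilde F$ is substochastic and acyclic. Fixed-point arithmetic with $O(\log n)$ fractional bits therefore adds only an arbitrarily small inverse polynomial to $\|f'\|$. ∎

**Lemma 4.2.** Vectors $x_a\ge e_a$ supported on $C_a$ and satisfying (1) can be computed for all $a$ in $O(R)$ passes and $n\lambda^{O(1)}$ space, w.h.p.

*Proof.* We treat all clusters in parallel, which Lemma 3.7 allows. Fix $C=C_a$ and let $\gamma=\Lambda^{-18}$. Apply Lemma 4.1 with $\sigma=e_a-\gamma\mathbf 1$ and entrywise error $\gamma/(2|C|)$. The result $z$ satisfies
$$r:=e_a+zQ_C-z\in[0,2\gamma]^C.$$

Let $x^*=e_a(I-Q_C)^{-1}$. Then $x^*-z=r(I-Q_C)^{-1}$ is nonnegative and has $\ell_1$ norm at most $2\gamma|C|\Lambda$. Set $x_a=\max(z,e_a)$ entrywise on $C$, and $x_a=0$ elsewhere. Then $z\le x_a\le x^*$ on $C$.

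At a vertex $u\in C$ with $x_a(u)=z(u)$, we have $q_a(u)\ge r(u)\ge0$. At every other vertex $x_a(u)=e_a(u)$, so $q_a(u)=(x_aQ)(u)\ge0$.

On $C$, we have $q_a=(x^*-x_a)(I-Q_C)$. Its $\ell_1$ norm is at most $4\gamma|C|\Lambda\le16\Lambda^{-5}\le\eta$. ∎

## 5 MPC Implementation for PageRank

In MPC, simulating walks of length $h$ by doubling takes $O(\log h)$ rounds. Doing so in every phase of Lemma 3.5 would multiply this by the number of phases. As in [1], we turn the product into a sum. In this section, $\lambda$ is the parameter of Theorem 2.

*Proof of Theorem 2.* The PageRank vector is
$$\frac\xi n\sum_{k\ge0}(1-\xi)^k\,\mathbf 1P^k,$$
and its entries are at least $\xi/n$. Truncating the sum at $h=\lceil4\ln n/\xi\rceil$ changes each entry by at most $n^{-4}$, a relative error of at most $\theta/n$.

Take states $(t,v)$ for $0\le t\le h$, and let $Q((t,u),(t+1,v))=(1-\xi)P(u,v)$. Put $\mu=\mathbf 1(I-Q)^{-1}$. The truncated PageRank of $v$ is $(\xi/n)\,\mu(h,v)$, and $1\le\mu\le n(h+1)$.

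We run the phases of Lemma 3.5 with $J=\lceil\log_\lambda(n(h+1))\rceil$ and $\alpha=\theta/(10(J+1))$. By (2), the final estimates are within $1\pm\theta/5$ of $\mu$, provided every phase satisfies (3). We obtain (3) from a different estimator.

In a *random forest*, every state independently chooses a successor according to $Q$, or none with the remaining probability. Consider phase $j$, with $T,\nu,\bar G,\mu'$ as in Lemma 3.5. For a state $v\notin T$, let $Y(v)$ be the total $\nu$-weight of the states whose forest path reaches $v$ without touching $T$. Then $\mathbb EY(v)=\mu'(v)$.

Two paths that reach $v$ use distinct states until they first meet, say at $w$, and they coincide afterward. Hence
$$\mathbb EY(v)^2\le\sum_w\mu'(w)^2\,\bar G(w,v)\le3\tau_j\sum_w\mu'(w)\bar G(w,v)\le3\tau_j(h+1)\,\mu'(v).$$
The last step holds because each layer contributes at most $\mu'(v)$ to the sum.

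By the Chebyshev and AM–GM inequalities, the average of $Y(v)$ over $\lceil24\lambda(h+1)/\alpha^2\rceil$ independent forests satisfies (3) with probability at least $3/4$. The median of $O(\log n)$ such averages satisfies it w.h.p.

The forests do not depend on $T$ or $\nu$. So we sample separate forests for all phases at the start, and list all their paths by pointer doubling, once. Sorting and prefix sums on polynomially many items take $O(1)$ rounds and linear total space [8]. The listing therefore takes $O(\log h)$ rounds.

Each phase then computes $\nu$, cuts every listed path at its first state in $T$, and adds up weights. This takes $O(1)$ sorts and prefix sums. The total is $O(\log h+J)$ rounds.

The layered graph takes $O(mh)$ space. There are $\tilde O(\lambda h/\theta^2)$ forests, and the paths of each take $O(nh^2)$ space. This gives the stated bounds. ∎
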